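\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx,mathtools,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{int}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{ques}{Question}

\begin{document}

\title{No Shrinking With Shortening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1988 Bing showed that the rings defining his wild involution of $S^3$ can be shrunk with almost no lengthening. They cannot all be shortened, and we prove that the same obstruction lies behind every wild periodic map. A periodic homeomorphism of a closed 3-manifold is conjugate to a diffeomorphism if and only if some conjugate preserves a compatible length metric that dominates a Riemannian one. We also find two exact thresholds of regularity. A bound $\omega(d)/d$ on the derivative, at distance $d$ from the fixed set, forces tameness if and only if $\omega$ satisfies Dini's condition. A derivative in the Lorentz space $L^{2,q}$, $q\geq1$, forces tameness if and only if $q=1$. So when stretching is measured by the derivative, there is a gap between tame and wild maps of the kind conjectured by Freedman and Starbird, and it ends exactly at the polylogarithmic bound that they found for Bing's example.
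\end{abstract}

\maketitle

\section{Introduction}

A periodic homeomorphism of a surface is always conjugate to a diffeomorphism. In 1952 Bing found an involution of $S^3$ that is not \cite{bing52}. Orientation preserving examples, eventually of every period, followed \cite{mz54,bing64}. Such maps are called \emph{wild}, and the others \emph{tame}. How irregular must a wild map be?

For Bing's own example there is a good answer. Put $u=\log(1/t)$ and, for small $t$,
\[
\omega_{j,\alpha}(t)=\frac{1}{u\,(\log u)(\log\log u)\cdots(\log^{(j)}u)^{1+\alpha}},
\]
where $\log^{(j)}$ is the $j$-fold logarithm. Freedman and Starbird proved that if $\alpha>0$, no conjugate of Bing's involution has modulus of continuity $\omega_{j,\alpha}$ \cite{fs22}. Their Gap Conjecture asserts that a similar bound, without the iterated logarithms, holds for every wild action on a 3-manifold. Their small displacement shrink \cite{fs25} was offered in part as a step toward removing those logarithms.

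Much less has been published about wild maps in general. Grillet proved that periodic maps whose powers are $(1+\frac1{4000})$-bi-Lipschitz are tame \cite{grillet}. Heinonen and Semmes asked whether a quasiconformal reflection of $S^3$ can be wild \cite[Question 26]{hs97}. Hamilton announced that it cannot, but a proof does not seem to have appeared; see \cite{grillet}. In the other direction, Onninen and Pankka built wild involutions in the Sobolev spaces $W^{1,p}$ for $p<2$ \cite{op21}.

\emph{Length}. In the one-dimensional model of a Bing shrink \cite{bing88,fs25}, each ring has two daughters whose lengths average to its own. So although the diameters tend to zero, some ring at every stage is as long as the first. A general wild map comes with no rings, but this feature survives. Suppose that a wild map of prime order is smooth off its fixed set. We show that there are points arbitrarily near the fixed set from which every path to the fixed set has a long image under some power of the map. Here ``long'' means longer than a fixed positive constant. Theorem \ref{thm:main} turns this into a characterization of tameness.

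\emph{Two thresholds}. The infinitesimal counterpart of a modulus of continuity $\omega$ is the bound $|Dg|\leq C\omega(d)/d$, where $d$ is the distance to the fixed set. Theorems \ref{thm:tame} and \ref{thm:wild} show that this bound forces tameness exactly when $\int_0\omega(t)\,dt/t<\infty$. For $\omega_{j,\alpha}$ that means $\alpha>0$. In this form, then, the estimate of \cite{fs22} holds for every wild periodic map, and its logarithms cannot be removed even for Bing's involution. The same two theorems locate the threshold of integrability at the Lorentz space $L^{2,1}$. Lipschitz and quasiconformal periodic maps lie on the tame side of it.

We do not prove the Gap Conjecture itself. A modulus of continuity does not bound the derivative, and we make no claim about the modulus of continuity of the examples in Theorem \ref{thm:wild}.

\emph{The method}. A short path rarely meets a random plane. Starting from many random disks with one boundary, we use convex duality to find an invariant metric whose least area disks meet our paths just as rarely. By the theory of Meeks and Yau \cite{my81,my82} these disks are disjoint, so they can be put in order, and the middle one meets none of the paths. Pardon's approximation theorem \cite{pardon} lets us argue in this way when the action is only continuous. The result is a Dehn lemma for the complement of the fixed set, and classical taming theorems finish the proof.

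\section{Short Paths and Dehn's Lemma}

In this section $V$ is a Riemannian 3-manifold without boundary, not necessarily compact. Let $g$ be a homeomorphism of $V$ of prime order, $G$ the group it generates, and $\Sigma$ its fixed set. The \emph{translates} of a set $X$ are the sets $hX$ with $h\in G\setminus\{1\}$, and its \emph{orbit} is $GX$. The \emph{total length} of a path $\sigma$ is
\[
\ell(\sigma)=\sum_{h\in G}\operatorname{length}(h\circ\sigma).
\]

\begin{defin}
The map $g$ is \emph{rectifiable} if it has the following two properties.
\begin{enumerate}
\item[(R1)] Every path in $V\setminus\Sigma$ is a uniform limit of paths of finite total length.
\item[(R2)] For every compact $C\subset V$ and $\epsilon>0$ there are $\delta>0$ and a union $\Omega$ of open balls, with radii summing to less than $\epsilon$, for which the following holds. Each point of $C$ within $\delta$ of $\Sigma$ is joined to $\Sigma$ by a path of diameter less than $\epsilon$, made of finitely many pieces, each either \emph{visible} or \emph{hidden}. The total lengths of the visible pieces sum to less than $\epsilon$, and every interior point of a hidden piece has its whole orbit in $\Omega$.
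\end{enumerate}
\end{defin}

The set $\Omega$ is needed only for the Lorentz space threshold, and on a first reading it may be taken empty. Rectifiability passes to invariant open subsets.

Call a smoothly embedded disk \emph{clear} if it misses the translates of its boundary. The boundary of a clear disk misses $\Sigma$, but its interior need not. We will use two theorems.

\emph{Smoothing} \cite[Theorem 1.1]{pardon}. Every continuous action of a finite group on a smooth 3-manifold is a uniform limit of smooth actions. If the action is smooth near a closed invariant set, the approximations can be chosen to agree with it near that set.

\emph{Least area disks} \cite{my81,my82}. Let $Y$ be a compact Riemannian 3-manifold whose boundary has nonnegative mean curvature. A smooth simple closed curve that is essential in $\partial Y$ and null-homotopic in $Y$ bounds a disk of least area, and every such disk is properly embedded. Two such disks whose boundaries are equal or disjoint either coincide or have disjoint interiors.

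Our first lemma replaces disks that cross one another and their translates by disks that do not, while keeping control of their intersections with many arcs at once.

\begin{lemma}\label{lm:sort}
Suppose that $G$ acts smoothly. Let $D_1,\dots,D_n$ be clear disks that coincide near their common boundary $\gamma$, and let $F$ be a compact invariant set missing them. Let $e_1,\dots,e_k$ be smooth arcs with endpoints in $F$, such that the arcs and all their translates are pairwise disjoint. Suppose that each $e_i$ meets just one of the disks, transversely in one interior point, and that its translates meet none.

Then there are embedded disks $\Delta_1,\dots,\Delta_m$ in $V\setminus F$, positive weights $p_1,\dots,p_m$ with sum $1$, and arcs $e_i'$ with the same endpoints as $e_i$, such that
\begin{enumerate}
\item the $\Delta_j$ have disjoint interiors and a common boundary $\gamma'$ parallel to $\gamma$, and their union misses its translates;
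\item $\sum_jp_j\,\#(\Delta_j\cap Ge_i')\leq 2/n$ for every $i$.
\end{enumerate}
We may take $\gamma'$, $e_i'$ and $\Delta_j$ in any given neighborhoods of $\gamma$, $e_i$ and $\bigcup_lGD_l$, respectively.
\end{lemma}

\begin{proof}
Choose a thin compact invariant neighborhood of $\bigcup_lGD_l$ that has smooth boundary and misses $F$. Arrange that it meets a thin tube about each $e_i$ in a cylinder $U_i=D^2\times I$, whose middle cross-section lies in the disk that $e_i$ crosses. Remove a much thinner invariant open tubular neighborhood of $G\gamma$, and call the result $Y$. The truncated disks $D_l$ have a common boundary $\gamma'$, which is an essential curve on a torus of $\partial Y$.

Give $Y$ an invariant metric that is a product on each $U_i$ and near $\partial Y$, and write $A$ for its area. Fix a smooth function $\rho\geq0$ of integral $1$, supported in the interior of $D^2$. Let $\rho_i$ be the invariant function that equals $\rho(z)$ at $(z,s)\in U_i$ and vanishes off $GU_i$. For any singular disk $\Delta$ in $Y$ bounded by $\gamma'$, define its \emph{loads} $a_i(\Delta)=\int_\Delta\rho_i\,dA$. The average of $a_i(D_l)$ over $l$ is $1/n$.

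For $\mu\in[0,\infty)^k$, multiply the metric by $1+\sum\mu_i\rho_i$. The new metric is invariant and has totally geodesic boundary, and in it $\Delta$ has area $A(\Delta)+\sum\mu_ia_i(\Delta)$. Call its least area disks \emph{$\mu$-minimizers}, and put
\[
\Phi(\mu)=\min_\Delta\Bigl[A(\Delta)+\sum_i\mu_i\bigl(a_i(\Delta)-\tfrac2n\bigr)\Bigr].
\]
This function is upper semicontinuous. Averaging over the $D_l$ shows that $\Phi(\mu)\leq\text{const}-\frac1n\sum\mu_i$. So $\Phi$ attains its maximum, and from now on $\mu$ is a point where it does.

Suppose that $\mu^{(t)}\to\mu$, and take a $\mu^{(t)}$-minimizer for each $t$. Parametrized conformally and normalized at three boundary points, these disks form an energy minimizing sequence for the metric of $\mu$. As in the solution of Plateau's problem, a subsequence converges weakly in $W^{1,2}$ to a $\mu$-minimizer. The energies converge, so the convergence is strong and the loads converge too. In particular, the load vectors of the $\mu$-minimizers form a compact set.

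We claim that the convex hull of this set contains a vector with all entries at most $2/n$. If not, there is a separating vector $v\in[0,\infty)^k$, with $\sum v_i(a_i(\Delta)-\frac2n)>0$ for every $\mu$-minimizer $\Delta$. For $t>0$ let $\Delta^t$ be a $(\mu+tv)$-minimizer. Then
\[
\Phi(\mu)\geq\Phi(\mu+tv)\geq\Phi(\mu)+t\sum_iv_i\bigl(a_i(\Delta^t)-\tfrac2n\bigr).
\]
So the last sum is at most $0$, and letting $t\to0$ gives a contradiction.

Thus there are distinct $\mu$-minimizers $\Delta_j$ and weights $p_j$ with $\sum_jp_ja_i(\Delta_j)\leq2/n$ for all $i$. Their translates are also least area disks, so (1) follows from the theorem of Meeks and Yau. Projection of $U_i$ to $D^2$ does not increase area, so
\[
a_i(\Delta_j)\geq\int_{D^2}\rho(z)\,\#\bigl(\Delta_j\cap G(\{z\}\times I)\bigr)\,dz .
\]
Hence some fiber $\{z\}\times I$ of $U_i$ satisfies the inequality in (2). Let $e_i'$ cross $Y$ along that fiber.
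\end{proof}

\begin{lemma}\label{lm:dehn}
Suppose that $g$ is rectifiable and that every embedded 2-sphere separates its component of $V$. Then the boundary of every clear disk is null-homotopic in $V\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $D$ be a clear disk with boundary $\gamma$. If its component of $V$ misses $\Sigma$, there is nothing to prove. Otherwise that component is invariant, so we may assume that $V$ is connected.

\emph{Random disks}. Take coordinates near $D$ in which it is the unit disk of the plane $x_3=0$. Choose a smooth function $\chi$ on $D$ that is $0$ near $\gamma$ and $1$ near $D\cap\Sigma$. For $a$ in a small ball about $0\in\R^3$, let $D_a$ be the graph of
\[
\chi(x_1,x_2)(a_0+a_1x_1+a_2x_2).
\]
These disks are clear. There is an invariant neighborhood $W$ of $\Sigma$ that meets each of them only where $\chi=1$. Choose $a$ uniformly at random. By Fubini's theorem there is a constant $L$ such that a subset of $W$ of diameter $r$ meets $D_a$ with probability at most $Lr$. By subdivision, the expected number of times that a path $\sigma$ in $W$ meets $GD_a$ is then at most $L\ell(\sigma)$. Here and below, paths of finite total length are parametrized by total length.

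Let $C$ be a compact invariant neighborhood of all the $D_a$. Apply (R2) to a compact neighborhood $C'$ of $C$, with $\epsilon\leq1/(100L)$. Take $\epsilon$ and $\delta$ so small that the paths provided lie in $W$.

\emph{A net and its tethers}. Let $S$ be the boundary of a closed smooth neighborhood of $\Sigma$ that lies in $W$ and within $\delta/2$ of $\Sigma$. Triangulate $S$ finely. Thicken each edge that meets $C$ to a thin 1-handle, and its vertices to 0-handles, staying in $C'\setminus\Sigma$ and within $\delta$ of $\Sigma$. Make the 0-handles so small that $D_a$ meets the orbit of their union with probability less than $1/4$.

By (R1), each 1-handle is traversed from end to end by a path of finite total length that misses its side. Cut these paths into finitely many parts of total length less than $\epsilon$. Continue each part to $\Sigma$ by a path from (R2), stopped when it first reaches $\Sigma$. Call the resulting paths \emph{tethers}. Counting the initial part as visible, each tether has visible total length less than $2\epsilon$.

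Call $D_a$ \emph{good} if
\begin{itemize}
\item it misses $\Omega\cap W$, the orbits of the 0-handles, and the orbits of the endpoints of all pieces of tethers, and
\item it does not contain two points of the orbit of any point of a tether.
\end{itemize}
The first condition holds with probability more than $1/2$. It keeps $GD_a$ away from the hidden pieces. Given the first condition, the second holds almost surely. Indeed, if $\sigma$ is a visible piece, $\sigma(s)\notin\Sigma$ and $h\neq h'$, then the parameters $a$ of the planes through both $h\sigma(s)$ and $h'\sigma(s)$ form at most a line. This line varies in a locally Lipschitz way with $s$, so it sweeps out a null set.

For a random good disk, the expected number of times that a given tether meets $GD_a$ is at most $4L\epsilon\leq1/25$. Choose $n$ independent good disks $D_1,\dots,D_n$, and call these disks and their translates \emph{walls}. By the law of large numbers, for large $n$ we can arrange that each tether meets the walls at most $n/10$ times. Almost surely no point of a tether lies on two walls.

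\emph{Smoothing the action}. Suppose that a tether $\tau$ meets a wall at time $s$, say $h\tau(s)\in D_l$. Choose a small closed ball $B$ about $h\tau(s)$ that meets $D_l$ in an equatorial disk and misses every other wall. We can take $B\subset W$, and take $h^{-1}B$ inside the 1-handle if $s$ belongs to the initial part of $\tau$. Choose a short interval $I$ about $s$ with $h\tau(I)\subset\Int B$. Outside these finitely many intervals, the tethers are at positive distance from the walls.

Now replace the action by a smooth one, with generator $\tilde g$, so close that all these containments and separations persist and the $D_l$ remain clear. Until the last step of the proof, translates, orbits and walls refer to the new action. Replace each $h\tau|_I$ by a polygonal arc in $B$ that has the same endpoints and crosses $D_l$ at most once, transversely, and change $\tau|_I$ accordingly. Choose all the crossing points distinct, and let $e_1,\dots,e_k$ be very short segments of these arcs about them.

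The last point $z$ of a tether is fixed by $g$ and lies on no wall. If the approximation is close enough, we can therefore join $z$ to $\tilde gz$ by a \emph{bridge}, a short arc in $W$ missing the walls. Let $F$ be the orbit of the 0-handles, the bridges, and what remains of the tethers when the interiors of the arcs $he_i$ are deleted from them.

Apply Lemma \ref{lm:sort}, keeping the new disks in $C$ and $G\gamma'$ away from the tethers and bridges. Reroute the tethers along the arcs $he_i'$. Every tether $\tau$ now satisfies
\begin{equation}\label{eq:load}
\sum_jp_j\,\#(\Delta_j\cap G\tau)\leq\frac n{10}\cdot\frac2n=\frac15 .
\end{equation}

\emph{The middle disk}. Let $\Theta=\bigcup\Delta_j$. The connected set $\tilde g\Theta$ lies in one component $R$ of $V\setminus\Theta$. Number the disks in their cyclic order around $\gamma'$, starting and ending next to $R$. Choose $j$ so that both $p_1+\dots+p_j$ and $p_j+\dots+p_m$ are at least $1/2$. If $j'<j<j''$, the sphere $\Delta_{j'}\cup\Delta_{j''}$ separates $\Int\Delta_j$ from $R$. So any path from $\Delta_j$ to $R$ that misses $\gamma'$ meets disks of total weight at least $1/2$.

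Suppose that $\Delta_j$ meets a tether $\tau$ at a point $y$. Travel from $y$ along $\tau$, across the bridge, and back along $\tilde g\tau$ to $\tilde gy\in R$. By \eqref{eq:load}, this path meets disks of total weight at most $1/5$, a contradiction. Hence $\Delta_j$ misses every tether. In particular it misses a path through each 1-handle, as well as the 0-handles.

\emph{Cutting off}. The complement of such a path in its 1-handle retracts onto the side of the handle. This is because the side is an annulus, and linking with the path extends the generator of its first cohomology. Composing $\Delta_j$ with these retractions gives a singular disk that is bounded by $\gamma'$ and misses the 1-skeleton of $S$. Make it transverse to $S$. Each circle in the preimage of $S$ maps into a single open triangle. Cap off the outermost circles in those triangles. The result misses $\Sigma$, and $\gamma'$ is homotopic to $\gamma$ in $V\setminus\Sigma$.
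\end{proof}

\section{A Taming Theorem}

From now on $M$ is a closed connected Riemannian 3-manifold. By Smith theory, the fixed set of a homeomorphism of $M$ of prime order is a finite disjoint union of points, circles and closed surfaces; see \cite{pardon}. We will use three criteria for tameness.
\begin{enumerate}
\item[(T1)] A closed surface $\Sigma\subset M$ is tame if every neighborhood $U$ of each $z\in\Sigma$ contains a neighborhood $U'$ such that loops in $U'\setminus\Sigma$ are null-homotopic in $U\setminus\Sigma$ \cite{bing61}.
\item[(T2)] A simple closed curve $\Sigma\subset M$ is tame if the same holds, for all small $U$, for those loops that are null-homologous in $U\setminus\Sigma$ \cite{bw73,cannon73}.
\item[(T3)] A periodic homeomorphism of $M$ is tame if the fixed set of each of its powers is tame \cite{moise80}, \cite[Corollary 2.3]{kl88}.
\end{enumerate}
We also use the equivariant loop theorem \cite{my81}, the Smith conjecture \cite{mb84}, the Poincar\'e conjecture, and the facts that 3-manifolds are smoothable and that homeomorphisms between them can be approximated by diffeomorphisms.

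\begin{thm}\label{thm:main}
For a periodic homeomorphism $f$ of $M$, the following are equivalent.
\begin{enumerate}
\item $f$ is conjugate to a diffeomorphism.
\item $f$ is conjugate to an isometry of a length metric that induces the topology of $M$ and is at least as large as the Riemannian distance.
\item Every power of $f$ of prime order is conjugate to a rectifiable homeomorphism.
\end{enumerate}
\end{thm}

\begin{proof}
To pass from (1) to (2), add the pullbacks of the Riemannian metric. For a metric as in (2), every path can be approximated by paths of finite length, and nearby points are joined by short paths. Translates have the same length, and Riemannian length is no larger. This gives (3), with $\Omega$ empty.

Assume (3). It is enough to prove that a rectifiable $g$ has a tame fixed set. For then the fixed set of any nontrivial power of $f$ is the fixed set of a periodic map on a tame submanifold of dimension at most $2$. So it is tame too, and (T3) applies. Let $\Sigma$ be a component of the fixed set of $g$ that is a surface or a circle. We will verify (T1) or (T2).

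\emph{Preparations}. These conditions are local, so we may work in an invariant neighborhood $V_0$ of $\Sigma$ that contains no other fixed points and has a retraction $r\colon V_0\to\Sigma$. We may also pass to a double cover, lifting $g$ so that it fixes the preimage of $\Sigma$; the lift is rectifiable. So if $\Sigma$ is a surface, we may assume that it is two-sided. Then $g$ exchanges the sides, since otherwise we could redefine it as the identity on one side, contrary to Newman's theorem. If $\Sigma$ is a circle, we may assume that $V_0$ is orientable. Then $g$ preserves orientation, by Smith theory.

Smooth the quotient $(V_0\setminus\Sigma)/G$ and pull back the smooth structure. Approximate the identity between the old and new structures by a diffeomorphism, with error tending to $0$ at $\Sigma$. This conjugates $g$ to a map that is smooth off $\Sigma$. The conclusion of Lemma \ref{lm:dehn} survives conjugation, because the conjugating map can be approximated by diffeomorphisms and clearness is an open condition. That conclusion is all we will use.

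Choose connected invariant open neighborhoods $V_0\supset V_1\supset\cdots$ closing down on $\Sigma$, such that each inclusion $V_j\to V_{j-1}$ is homotopic to $r$. For $j\geq1$, a closed surface in $V_j$ is homologous mod $2$ in $V_{j-1}$ to zero or to the two-sided surface $\Sigma$. It therefore separates, and Lemma \ref{lm:dehn} applies to $V_j$.

We also need a local form of that lemma.

\begin{itemize}
\item[($*$)] \emph{Let $B$ be a smooth ball whose orbit lies in a chart, and let $C\subset\Int B$ be compact and invariant. Suppose that $c$ bounds a clear disk in $V_0\setminus C$ and that $Gc\subset\Int B$. Then $c$ is null-homotopic in $G(\Int B)\setminus(\Sigma\cup C)$.}
\end{itemize}

\noindent To see this, surger the disk along innermost circles of its intersection with $\partial B$. This produces a clear disk in $\Int B\setminus C$. Now apply Lemma \ref{lm:dehn} to $G(\Int B)\setminus C$.

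\emph{An incompressible surface}. Fix $j\geq2$. Choose a compact invariant neighborhood of $\Sigma$ in $V_{j+1}$ with smooth boundary. Compress the image of that boundary in $(V_j\setminus\Sigma)/G$ for as long as possible, and let $\mathcal S_j$ be the preimage of the result. This closed invariant surface separates $\Sigma$ from $V_0\setminus V_j$, and its components are $\pi_1$-injective in $V_j\setminus\Sigma$. Its loops can be pushed off the scars of the compressions and into $V_{j+1}$. Hence $r_*$ is injective on the image of the fundamental group of each component in $\pi_1(V_j)$.

\emph{The case of a surface}. The components of $\mathcal S_j$ are $\pi_1$-injective in $V_j$. For otherwise the loop theorem gives a compressing disk. The translate of its boundary lies in $\mathcal S_j$, on the other side of $\Sigma$, so the disk is clear. Lemma \ref{lm:dehn} then contradicts injectivity in $V_j\setminus\Sigma$. It follows that $r$ is $\pi_1$-injective on each component of $\mathcal S_j$.

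Given $z$ and $U$, choose a smooth ball $B$ about $z$ whose orbit lies in $U$ and in a chart. Choose a smaller ball $B'$ about $z$ such that $GB'\subset\Int B$ and $r(B')$ lies in a disk of $\Sigma$. Let $\alpha$ be a loop in $B'\setminus\Sigma$. Take $j$ so large that $V_j$ misses $\alpha$, and take $\mathcal S_j$ transverse to $\partial B'$.

Every loop in $\mathcal S_j\cap B'$ is null-homotopic in $\mathcal S_j$. So the components of $\mathcal S_j\cap B'$ are planar, and each of their boundary circles bounds a disk in $\mathcal S_j$. Such a disk lies on one side of $\Sigma$, so it is clear. By ($*$), the boundary circles are null-homotopic in $U\setminus\Sigma$. By planarity, so are all loops in $\mathcal S_j\cap B'$. Now contract $\alpha$ in $B'$, transversely to $\mathcal S_j$, and cap off the outermost circles of intersection in $U\setminus\Sigma$. This verifies (T1).

\emph{The case of a circle: thin solid tori}. Each component of $\mathcal S_j$ bounds a compact region in $V_{j-1}$. The mod $2$ sum of these regions contains $\Sigma$, as it did before the compressions. The regions that contain $\Sigma$ are nested, so the smallest is invariant. Call it $N_j$, and its boundary $S$. Let $\tilde g$ generate a smooth action that agrees with the given one outside a small neighborhood of $\Sigma$ in $V_j\cap\Int N_j$. We claim that $N_j$ is a solid torus whose core is $\Fix(\tilde g)$.

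Compress $S$ in $V_j$, equivariantly for $\tilde g$, until every component is $\pi_1$-injective. By the equivariant loop theorem, each step can use a disk that either misses its translates, or is invariant and meets $\Fix(\tilde g)$ in one interior point. (An invariant disk on which $\tilde g$ acts as a reflection can be pushed off its translate.) We can slide the boundary of the disk equivariantly off the earlier scars, so that it lies in $S$. It is essential in $S$, because by induction a disk bounded by it in $S$ would contain none of the earlier curves, and so would survive in the current surface. If the compressing disk missed its translates, it would be clear for $g$ as well, and Lemma \ref{lm:dehn} would contradict the injectivity of $S$ in $V_j\setminus\Sigma$. So all the compressing disks are invariant.

At the end, the fundamental group of each component embeds in $\pi_1(\Sigma)=\Z$, so each component is a sphere. The surface $S$ itself is not a sphere, since $g$ acts on it freely and preserves its orientation. So each final sphere carries a scar, is invariant, and has exactly two fixed points. Each scar contains one fixed point and $S$ contains none. Thus every sphere has exactly two scars, and $S$ is a union of annuli, hence a torus.

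The first compressing disk meets $\Fix(\tilde g)$, so it lies in $N_j$. Cutting $N_j$ along it leaves a manifold bounded by a sphere. The fundamental group of this manifold injects into $\pi_1(V_{j-2})$, so it is trivial or $\Z$. It is not $\Z$, because closed surfaces in $V_{j-1}$ separate. So the manifold is a ball. By Smith theory and the Smith conjecture, the fixed set in this ball is one unknotted arc. This proves the claim.

Now let $\alpha$ be a loop that misses $\Sigma$, lies in a ball in $\Int N_j$, and bounds there a singular disk with algebraic intersection number zero with $\Sigma$. Choose $k$ so that $N_k\subset\Int N_j\setminus\alpha$. One $\tilde g$ serves for both solid tori, so they have a common core, and $N_j\setminus\Int N_k\cong T^2\times I$. Since $N_k$ retracts to $\Sigma$, that core is homologous in $N_k$ to $\pm\Sigma$. So $\alpha$ is null-homologous in $T^2\times I$. We conclude that $\alpha$ is null-homotopic in $N_j\setminus\Sigma$.

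\emph{The case of a circle: small homotopies}. It remains to make this null-homotopy small. Let $z\in\Sigma$, and let $U$ be a neighborhood of $z$ contained in a chart. Identify $\Sigma$ with a round circle, and extend the distance from $z$ to a continuous invariant function $u$ on $V_0$ that is smooth off $\Sigma$. Choose a small $t>0$ that is a regular value off $\Sigma$. About the two points of $\Sigma$ where $u=t$, choose smooth balls $B_+$ and $B_-$ whose orbits are disjoint, lie in $U$, and miss $z$. Take $j$ so large that
\[
V_{j-1}\cap\{u\leq t\}\subset U\qquad\text{and}\qquad V_{j-1}\cap\{u=t\}\subset\Int B_+\cup\Int B_- .
\]

Let $\alpha$ be a loop very near $z$ that is null-homologous in $U\setminus\Sigma$. By the previous step it bounds a singular disk $E$ in $V_{j-1}\setminus\Sigma$. Choose compact invariant subsurfaces $P_\pm\subset\Int B_\pm\setminus\Sigma$ of the level $\{u=t\}$, whose interiors contain all points of $E$ on that level. Put
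\[
X_\pm=G(\Int B_\pm)\setminus(\Sigma\cup\partial P_\pm).
\]
Compress $P_\pm/G$ in $X_\pm/G$ for as long as possible. Let $P_\pm'$ be the preimage of the result, so that its interior is $\pi_1$-injective in $X_\pm$.

That interior is in fact $\pi_1$-injective in $V_0\setminus(\Sigma\cup\partial P_\pm)$. For otherwise the loop theorem gives a compressing disk in the quotient. Slide its boundary off the scars and lift it. We get a clear disk that misses $\partial P_\pm$ and has its boundary in $P_\pm$. By ($*$), this boundary is null-homotopic in $X_\pm$, a contradiction.

Make $E$ transverse to $P_+'\cup P_-'$. Since $E$ misses $\Sigma\cup\partial P_\pm$, each circle of intersection is null-homotopic in $P_+'$ or $P_-'$. Cap off the outermost circles in those surfaces, which lie in $U\setminus\Sigma$. Consider a point of the remaining outer part of $E$ that is not in $GB_+\cup GB_-$. It is joined to $\alpha$ by a path in $E$ that misses $P_\pm'$. Now $P_\pm$ and $P_\pm'$ differ by a mod $2$ boundary in $GB_\pm$. So the path crosses $\{u=t\}$ an even number of times, and the point lies in $V_{j-1}\cap\{u<t\}\subset U$. Thus $\alpha$ is null-homotopic in $U\setminus\Sigma$, which verifies (T2).
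\end{proof}

\section{Two Sharp Thresholds}

By a \emph{modulus} we mean a continuous concave increasing function $\omega$ with $\omega(0)=0$. Then $\omega(t)/t$ is nonincreasing. Recall that a function $\rho$ with decreasing rearrangement $\rho^*$ lies in the Lorentz space $L^{2,q}$ if $t^{1/2}\rho^*(t)\in L^q(dt/t)$. On $M$, for $p>2$ and $q>1$, we have $L^p\subset L^{2,1}\subset L^{2,q}$.

\begin{thm}\label{thm:tame}
A periodic homeomorphism $f$ of $M$ is tame if either of the following holds.
\begin{enumerate}
\item There is a modulus $\omega$ with $\int_0^1\omega(t)\,dt/t<\infty$ such that each power $g$ of prime order is locally Lipschitz off $\Fix(g)$ and satisfies
\[
|Dg(x)|\leq C\,\frac{\omega(d)}{d},\qquad d=\operatorname{dist}(x,\Fix(g)),
\]
almost everywhere there.
\item Each power of prime order has a weak derivative in $L^{2,1}$.
\end{enumerate}
\end{thm}

Part (2) includes Lipschitz maps, and also quasiconformal maps, which lie in $W^{1,3}$.

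\begin{proof}
We show that each power $g$ of prime order is rectifiable. In case (1), property (R1) is immediate. Along a shortest geodesic from $x$ to $\Sigma=\Fix(g)$, the distance to $\Sigma$ equals the remaining length. So each translate of this geodesic has length at most $C\int_0^d\omega(t)\,dt/t$, which tends to $0$ with $d$. This gives (R2), with $\Omega$ empty.

In case (2), put $\rho=\sum_{h\in G}|Dh|$, and write $I\rho(x)=\int_M\rho(y)\operatorname{dist}(x,y)^{-2}dy$. Join two nearby points $x,y$ by a broken geodesic, with its corner chosen at random within $\operatorname{dist}(x,y)$ of $x$. For almost every corner the total length is at most the integral of $\rho$ along the path. Averaging in polar coordinates, we find a path with
\begin{equation}\label{eq:pencil}
\ell\leq C\bigl(I\rho_1(x)+I\rho_1(y)+b\operatorname{dist}(x,y)\bigr),
\end{equation}
where $b\geq0$ is any constant and $\rho_1=\max(\rho-b,0)$. Since $I\rho_1$ is finite almost everywhere, (R1) follows.

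Next we need a standard estimate for one-dimensional Hausdorff content (compare \cite{kk18}):
\begin{equation}\label{eq:content}
\mathcal H^1_\infty\{I\rho_1>\lambda\}\leq C\lambda^{-2}\|\rho_1\|_{2,1}^2 .
\end{equation}
By Frostman's lemma, it suffices to bound the mass $|\nu|$ of a measure $\nu$ on this set that gives each ball of radius $s$ mass at most $s$. Let $\mathcal M\nu$ be its maximal function. Splitting the integral at radius $s$ gives $I\nu\leq C(s\,\mathcal M\nu+1/s)$, and so $I\nu\leq C(\mathcal M\nu)^{1/2}$. The weak type maximal inequality then gives $\|I\nu\|_{2,\infty}\leq C|\nu|^{1/2}$. Therefore
\[
\lambda|\nu|\leq\int I\rho_1\,d\nu=\int\rho_1\,I\nu\leq C\|\rho_1\|_{2,1}|\nu|^{1/2},
\]
which proves \eqref{eq:content}.

Given $\epsilon$, choose $\lambda$ small and then $b$ large. By \eqref{eq:content} we can cover $\{I\rho_1>\lambda\}$ by a union $\Omega$ of open balls whose radii sum to less than $\epsilon$. By \eqref{eq:pencil}, any two sufficiently close points outside $\Omega$ are joined by a path of total length less than $\epsilon/(2|G|)$.

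Let $\sigma$ be a very short geodesic from a point to $\Sigma$. Follow it to the first time $s$ at which some $h\sigma(s)$ lies outside $\Omega$. Let $s'$ be the last time at which $h\sigma(s')$ lies outside $\Omega$, for that same $h$. Join $h\sigma(s)$ to $h\sigma(s')$ as above, and use the image of this path under $h^{-1}$ in place of $\sigma|_{[s,s']}$. Continue from $s'$ with the remaining elements of $G$. We insert at most $|G|$ visible pieces, and the rest of $\sigma$ is hidden. This gives (R2).
\end{proof}

To see that both parts are sharp, we return to Bing's decomposition. The small displacement shrink of \cite{fs25} spreads the rotations over many generations of rings. Here we keep Bing's rotations, and spread each one over many scales of thickness.

\begin{thm}\label{thm:wild}
Let $\omega$ be a modulus with $\int_0^1\omega(t)\,dt/t=\infty$. Then Bing's involution has a conjugate $J$ that is smooth off a Cantor set and satisfies $|DJ|\leq C\omega(d)/d$, where $d>0$ is the distance to $\Fix(J)$. It also has a conjugate whose weak derivative lies in $L^{2,q}$ for every $q>1$.
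\end{thm}

\begin{proof}
Let $R$ be the standard reflection of $S^3$. We construct the $R$-invariant rings of Bing's decomposition stage by stage, together with diffeomorphisms $H_k$ of $S^3$, starting from the identity. Put $J_k=H_kRH_k^{-1}$.

\emph{One stage}. Give a ring of stage $k$ coordinates $S^1\times D^2$ in which $R(\theta,z)=(-\theta,z)$. Choose two points $a\pm b$ on its core, radii $r>r'>0$, and a smooth function $\tau(s)$ that is $1$ for $s\leq r'$ and $0$ for $s\geq r$. Place a symmetric pair of Bing daughters in $\{|z|<r'\}$, with their clasps at $\theta=\pm b$. Let
\[
h(\theta,z)=\bigl(\theta+a\tau(|z|),z\bigr).
\]
Do this in every ring of stage $k$, and put $H_{k+1}=H_kh$. The map $h$ carries the clasps to $a\pm b$.

\emph{Shrinking}. We choose the clasp points by a version of Bing's count. Given $\epsilon>0$, cut each core into an even number $m$ of arcs whose images under $H_k$ have diameter less than $\epsilon$. Put the clasps at two opposite cut points. Each daughter then follows $m/2$ of the arcs forward and back. At each of its two turns, an arc and its return can be counted as one arc. So if the daughters are thin and their clasps tight, each has its core cut into $m-2$ arcs with images of diameter less than $\epsilon$. After finitely many stages the images of all rings have diameter less than $2\epsilon$. We then begin again with $\epsilon/2$.

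Hence the $H_k$ converge to a map that shrinks Bing's decomposition, and the $J_k$ converge uniformly to a Bing involution $J$. The images of the stages intersect in a Cantor set of fixed points, off which the $J_k$ are locally eventually constant. We remain free to choose $r$ as small as we like, and to choose $\tau$.

\emph{The derivative}. We have $hRh^{-1}(\theta,z)=(-\theta+2a\tau(|z|),z)$. So $J_{k+1}=J_k$ outside the tubes $H_k\{|z|\leq r\}$. Inside them,
\[
|DJ_{k+1}|\leq C_k\bigl(1+|\tau'(|z|)|\bigr),
\]
where $C_k\geq1$ does not depend on $r$, $r'$ or $\tau$. A meridian disk of a solid torus meets every iterated Bing double in it \cite{bing52}. So each disk $H_k(\{\theta\}\times\{|z|\leq r'\})$ meets the Cantor set. After enlarging $C_k$, the point $H_k(\theta,z)$ of the tube is therefore at distance $d\leq C_ks$ from $\Fix(J)$, where $s=\max(|z|,r')$. Then $\omega(d)/d\geq\omega(s)/(C_ks)$, and it is enough to arrange that
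\[
1+|\tau'(s)|\leq\frac{\omega(s)}{C_k^2\,s}\qquad\text{for }0<s\leq r .
\]
Because the integral diverges, $\omega(s)/s\to\infty$ as $s\to0$. So the right side is at least $2$ if $r$ is small. Half of the right side still has infinite integral over $(0,r)$, which leaves room for $\tau$ to climb from $0$ to $1$ at some positive radius $r'$. Outside all the tubes, $J=R$. This proves the first statement.

For the second, take $\omega(s)=1/\log(1/s)$ for small $s$. Then $DJ_{k+1}-DJ_k$ is supported in the tubes, where it is bounded by a constant depending on $k$ times $1/(|z|\log(1/|z|))$. This function lies in $L^{2,q}$ for every $q>1$, and its norm over $\{|z|\leq r\}$ tends to $0$ with $r$. Choose $r$ so that $DJ_{k+1}-DJ_k$ has norm at most $2^{-k}$ in $L^{2,\,1+1/(k+1)}$. Then the $DJ_k$ converge in $L^{2,q}$ for every $q>1$, and their limit is the weak derivative of $J$.
\end{proof}

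\section{Conclusion and Questions}

Bing's rings become small without becoming short. By Theorem \ref{thm:main}, every wild periodic map of a closed 3-manifold does something of the same kind, in every system of coordinates. Our proof sees length and does not see diameter, and that difference separates it from the Gap Conjecture.

\begin{ques}
A map with a good modulus of continuity can still send a short path to a long one by folding it many times. The Gap Conjecture predicts that folding of this kind cannot be arranged cheaply. Is there a version of Lemma \ref{lm:dehn} that charges for such folds only in proportion to the logarithm of the complexity needed to produce them?
\end{ques}

\begin{ques}
Part (2) of Theorem \ref{thm:main} does not imply tameness in dimension four, where there are wild Lipschitz involutions \cite{fs22}. Those examples have fixed sets that are not manifolds, and owe nothing to Bing's rings. What is the best regularity, up to conjugacy, of the product of Bing's involution with the identity of a circle?
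\end{ques}

\begin{thebibliography}{Can73}

\bibitem[Bin52]{bing52} R. H. Bing, \emph{A homeomorphism between the 3-sphere and the sum of two solid horned spheres}, Ann. of Math. (2) \textbf{56} (1952), 354--362.

\bibitem[Bin61]{bing61} R. H. Bing, \emph{A surface is tame if its complement is 1-ULC}, Trans. Amer. Math. Soc. \textbf{101} (1961), 294--305.

\bibitem[Bin64]{bing64} R. H. Bing, \emph{Inequivalent families of periodic homeomorphisms of $E^3$}, Ann. of Math. (2) \textbf{80} (1964), 78--93.

\bibitem[Bin88]{bing88} R. H. Bing, \emph{Shrinking without lengthening}, Topology \textbf{27} (1988), 487--493.

\bibitem[BW73]{bw73} W. S. Boyd and A. H. Wright, \emph{A 1-alg simple closed curve in $E^3$ is tame}, Canad. J. Math. \textbf{25} (1973), 646--656.

\bibitem[Can73]{cannon73} J. W. Cannon, \emph{ULC properties in neighbourhoods of embedded surfaces and curves in $E^3$}, Canad. J. Math. \textbf{25} (1973), 31--73.

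\bibitem[FS22]{fs22} M. Freedman and M. Starbird, \emph{The geometry of the Bing involution}, arXiv:2209.07597.

\bibitem[FS25]{fs25} M. Freedman and M. Starbird, \emph{Shrinking without doing much at all}, Algebr. Geom. Topol. \textbf{25} (2025), 2099--2114.

\bibitem[Gri22]{grillet} L. Grillet, \emph{Smoothing finite-order bilipschitz homeomorphisms of 3-manifolds}, arXiv:2202.07294.

\bibitem[HS97]{hs97} J. Heinonen and S. Semmes, \emph{Thirty-three yes or no questions about mappings, measures, and metrics}, Conform. Geom. Dyn. \textbf{1} (1997), 1--12.

\bibitem[KK18]{kk18} M. V. Korobkov and J. Kristensen, \emph{The trace theorem, the Luzin $N$- and Morse--Sard properties for the sharp case of Sobolev--Lorentz mappings}, J. Geom. Anal. \textbf{28} (2018), 2834--2856.

\bibitem[KL88]{kl88} S. Kwasik and K. B. Lee, \emph{Locally linear actions on three-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{104} (1988), 253--260.

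\bibitem[MY81]{my81} W. H. Meeks III and S.-T. Yau, \emph{The equivariant Dehn's lemma and loop theorem}, Comment. Math. Helv. \textbf{56} (1981), 225--239.

\bibitem[MY82]{my82} W. H. Meeks III and S.-T. Yau, \emph{The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. \textbf{179} (1982), 151--168.

\bibitem[Moi80]{moise80} E. E. Moise, \emph{Statically tame periodic homeomorphisms of compact connected 3-manifolds. II. Statically tame implies tame}, Trans. Amer. Math. Soc. \textbf{259} (1980), 255--280.

\bibitem[MZ54]{mz54} D. Montgomery and L. Zippin, \emph{Examples of transformation groups}, Proc. Amer. Math. Soc. \textbf{5} (1954), 460--465.

\bibitem[MB84]{mb84} J. W. Morgan and H. Bass (eds.), \emph{The Smith conjecture}, Academic Press, 1984.

\bibitem[OP21]{op21} J. Onninen and P. Pankka, \emph{Bing meets Sobolev}, Rev. Mat. Iberoam. \textbf{37} (2021), 1897--1916.

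\bibitem[Par21]{pardon} J. Pardon, \emph{Smoothing finite group actions on three-manifolds}, Duke Math. J. \textbf{170} (2021), 1043--1084.

\end{thebibliography}

\end{document}
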